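# Random matrix statistics of the Anderson Hamiltonian on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Schrödinger operator with a white noise potential of arbitrary fixed strength on the two-dimensional unit sphere is considered. Its eigenvalues are shown to form clusters with a semicircular profile. For almost every realization of the potential, the local eigenvalue statistics in the bulk of the clusters converge at high energy to those of the Gaussian orthogonal ensemble. The corresponding normalized eigenfunctions grow in the supremum norm more slowly than any power of the eigenvalue. The proofs rest on a comparison of angular power spectra and on truncation estimates for a lognormal diffusion operator.

## 1. Introduction

The subject of this paper is the high-energy spectrum of the Anderson Hamiltonian

$$H=-\Delta+g\xi\quad\text{on }\mathbb S^2. \tag{1.1}$$

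Here $\xi$ is white noise, that is, the isotropic Gaussian random field (iGRF) with constant angular power spectrum, and $g>0$ is fixed. Neither the domain nor the potential varies with the energy.

Gor'kov and Eliashberg [11] predicted that the levels of a particle in a disordered grain follow random matrix statistics, and Efetov [9] derived this at a physical level of rigor. The conjecture of Bohigas, Giannoni, and Schmit [5] makes the same prediction for chaotic systems. Proving it for a Schrödinger operator with a local potential in dimension at least two is a long-standing problem. We solve this problem for (1.1).

The closest rigorous result that we know is due to Valkó and Virág [24]. They obtain the statistics of the Gaussian orthogonal ensemble (GOE) on a sequence of long thin boxes with vanishing disorder. Universality is also known for random band matrices [7], and the one-dimensional operator with white noise is analyzed in [8]. On surfaces, (1.1) is constructed in [2, 18], where Weyl's law is proved. The best eigenfunction bound known to us is $\|\psi\|_\infty\le C\lambda^{1/4+\varepsilon}$, from [19]. We know of no earlier fixed Schrödinger operator on a compact manifold of dimension at least two with proven GOE statistics.

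To describe the results, let $N=2\ell+1$ and, for $0<\kappa<1$, set

$$I_\ell(\kappa)=\{\lambda:\ |\lambda-\ell(\ell+1)|\le(2-\kappa)g\sqrt N\},\qquad \varrho(\lambda)=\frac{\sqrt{4g^2N-(\lambda-\ell(\ell+1))^2}}{2\pi g^2}.$$

The following statements hold almost surely as $\ell\to\infty$.

- The eigenvalues in $I_\ell(\kappa)$ have density $\varrho$. Their correlation functions, averaged over any unit energy window, converge to those of the GOE (Theorem 5.2).
- All normalized eigenfunctions with eigenvalue $\lambda\in I_\ell(\kappa)$ satisfy $\|\psi\|_\infty\le C\lambda^\varepsilon$ (Theorem 6.1).

For small $\kappa$ these windows contain all but an arbitrarily small proportion of the spectrum. The second statement has the strength conjectured by Iwaniec and Sarnak [14] for arithmetic surfaces. Without a potential, bounds of this kind require a suitable choice of eigenbasis: see [25] for random bases, and [12] for bounded bases on spheres of dimension at least three. Here no choice is made.

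Our starting point is the approach of Herrmann, Lang, and Schwab [13]. By the addition theorem, Gaussian moment bounds on the sphere depend only on the angular power spectrum, and so do the regularity and truncation error of lognormal diffusion problems. We use this approach in two places. After an exponential transformation [10, 17], $H$ becomes a lognormal diffusion operator with a lower order term, which can be truncated at a polynomial frequency. The same variance computation then controls the coupling between eigenspaces of $\Delta$. Finally, a comparison of power spectra shows that $\xi$ contains an independent summand that acts on one eigenspace exactly as a GOE matrix.

The idea that planar disorder acts on an energy shell like a random matrix goes back to [3, 16]. Eigenvalue clusters for smooth potentials are studied in [26]. The use of a small Gaussian component is the strategy of Erdős, Schlein, and Yau (see [4]), and we rely on its fixed energy form in [15]. For a different kind of quenched universality, see [6]. The main difficulty here is that the Gaussian component also couples to all other eigenspaces. In operator norm, this error exceeds the level spacing.

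Throughout, $\mathbb S^2$ carries the uniform probability measure, and functions are identified with multiplication operators. The symbol $\|\cdot\|$ is the $L^2$ norm or the operator norm. The eigenvalues of a symmetric $N\times N$ matrix $A$ are $\nu_1(A)\le\dots\le\nu_N(A)$. Constants $c,C$ do not depend on $\ell$, and $C_\omega$ denotes an almost surely finite random constant.

An event holds *with overwhelming probability* (w.o.p.) if, for every $p$, its complement has probability at most $N^{-p}$ for large $\ell$. We write $\Phi\prec\Psi$ if $|\Phi|\le N^\varepsilon\Psi$ w.o.p. for every $\varepsilon>0$. Both notions are uniform in deterministic parameters. They survive unions over polynomially many parameters, and for polynomially bounded variables they pass to moments and conditional expectations.

The paper is organized as follows. Section 2 treats iGRFs and the matrices that they induce. In Section 3 the operator is constructed and truncated. Section 4 reduces it to one eigenspace of the Laplacian. Eigenvalue statistics are analyzed in Section 5 and eigenfunctions in Section 6. The appendices contain the quoted probabilistic results and one longer proof.

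## 2. Isotropic Gaussian random fields and their matrices

Let $(Y_{km})$ be real orthonormal spherical harmonics. Let $P_k$ be the projection onto the space $\mathcal H_k$ of degree $k$, and let $\Pi_L=\sum_{k\le L}P_k$. With the Legendre polynomials $p_k$, the addition theorem reads

$$P_k(x,y)=(2k+1)p_k(x\cdot y),\qquad \sum_mY_{km}(x)^2=2k+1. \tag{2.1}$$

A centered iGRF with angular power spectrum $(A_k)$ is a series $\sum\sqrt{A_k}\gamma_{km}Y_{km}$ with independent standard normal $\gamma_{km}$. White noise has $A_k=1$.

**Theorem 2.1** ([13, Theorem 2.2]). *Let $T$ be a continuous centered iGRF with $\sum A_kk^{1+\beta}<\infty$. If $\iota\in\mathbb N_0$, $\gamma\in(0,1)$, $\iota+\gamma<\beta/2$, and $1\le p<\infty$, then*

$$\|T-\Pi_LT\|_{L^p(\Omega;C^{\iota,\gamma})}\le C\Big(\sum_{k>L}A_kk^{1+\beta}\Big)^{1/2},$$

*with $C$ independent of $L$ and of the spectrum.*

For large $\ell$ we write $P=P_\ell$ and $Q=I-P$. Let $K$ be the power of two in $[\ell^{72},2\ell^{72})$, and let $M=K^{16}$. Distance from $\mathcal H_\ell$ is measured by the weight

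$$B=\sum_kb_kP_k,\qquad b_k=\Big(1+\frac{|k-\ell|(k+\ell+1)}{N}\Big)^{-1/2},\qquad \|U\|_B:=\|BUB\|.$$

Then $BP=P$, the range of $B$ is $H^1$, and direct summation gives

$$b_k\le\frac{C\ell}{1+k},\qquad \sum_{k\le M}(2k+1)b_k^2\le CN\log N,\qquad \sum_kb_k^2(1+k)^{1/4}\le CN^{1/4}\log N. \tag{2.2}$$

Sogge's inequality [22] states that $\|f\|_4\le C(1+k)^{1/8}\|f\|$ on $\mathcal H_k$. Together with the Cauchy–Schwarz inequality, it yields

$$\|Bf\|_4\le CN^{1/8}(\log N)^{1/2}\|f\|,\qquad f\in L^2. \tag{2.3}$$

**Proposition 2.2.** *Let $h$ be a centered iGRF with $A_k\le\beta$ for $k\le K$ and $A_k=0$ for $k>K$. Then $\|h\|_B\prec\sqrt{\beta N}$.*

*Proof.* Let $B_M=B\Pi_M$. For $f\in L^2$, Bessel's inequality and (2.1) give

$$\mathbb E\|B_Mhf\|^2\le\beta\sum_{k\le M}\sum_mb_k^2\|fY_{km}\|^2=\beta\|f\|^2\sum_{k\le M}(2k+1)b_k^2.$$

Hence $\|\mathbb E(B_MhB_M)^2\|\le C\beta N\log N$, and (A.1) bounds $B_MhB_M$ as claimed. The remaining part is negligible, since $\|B-B_M\|\le C\ell/M$ and $\|h\|_\infty\le(K+1)\|h\|\prec\sqrt\beta K^2$. ∎

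A GOE matrix $X$ on $\mathcal H_\ell$ is a symmetric matrix whose coordinates in a Hilbert–Schmidt orthonormal basis are independent $\mathcal N(0,2/N)$ variables. The next result represents it by a potential.

**Proposition 2.3.** *There is a spectrum $(A_k^{\rm G})$, supported on the even $k\le2\ell$ and bounded by $8$, such that $N^{-1/2}PhP$ is a GOE matrix whenever $h$ is a centered iGRF with this spectrum.*

*Proof.* The Hilbert–Schmidt product of $PfP$ and $Pf'P$ is $\iint f(x)f'(y)P(x,y)^2$. By the Funk–Hecke formula, the matrices $PY_{km}P$ are therefore orthogonal, with squared norms $\mu_k=\frac{N^2}2\int_{-1}^1p_\ell^2p_k$. Let $\alpha_j=4^{-j}\binom{2j}j$. Adams' formula [1] gives

$$\mu_{2j}=\frac{N^2}{2\ell+2j+1}\,\frac{\alpha_j^2\,\alpha_{\ell-j}}{\alpha_{\ell+j}},\qquad 0\le j\le\ell.$$

The sequence $(\alpha_j)$ decreases, and $\alpha_j^2\ge1/(4j)$ for $j\ge1$. Thus $\mu_{2j}\ge1/4$.

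Moreover, $\sum_{j=0}^\ell(4j+1)=N(N+1)/2$. Hence the matrices $\mu_{2j}^{-1/2}PY_{2j,m}P$ form an orthonormal basis of the symmetric matrices. Set $A^{\rm G}_{2j}=2/\mu_{2j}$. ∎

## 3. Existence, regularity, and truncation of the operator

Let $\xi_0$ be the mean of $\xi$ over the sphere. For $L$ a power of two, define

$$T_L=g\sum_{k=1}^L\frac{P_k\xi}{k(k+1)},\qquad c_L=\mathbb E|\nabla T_L(x)|^2=g^2\sum_{k=1}^L\frac{2k+1}{k(k+1)},$$

and set $Z_L=|\nabla T_L|^2-c_L$ and $a_L=e^{-2T_L}$. The truncated operator is

$$H_L=-\Delta+g\Pi_L\xi+c_L.$$

Substitute $u=e^{-T_L}v$ and integrate by parts. The form of $H_L$ and the $L^2$ product become

$$\mathfrak q_L(v,w)=\int a_L\nabla v\cdot\nabla w+\langle g\xi_0-Z_L,a_Lvw\rangle,\qquad \mathfrak m_L(v,w)=\int a_Lvw.$$

**Lemma 3.1.** *There are $T\in C^{0,3/4}$ and $Z\in H^{-1/2}$ such that, almost surely,*

$$\|T-T_L\|_{C^{0,3/4}}+\|Z-Z_L\|_{H^{-1/2}}\le C_\omega L^{-1/6},\qquad\|\nabla T_L\|_\infty\le C_\omega L^{1/12}.$$

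*Proof.* The spectrum of $T=\lim T_L$ is of order $k^{-4}$. Theorem 2.1 with $\beta=8/5$ bounds the moments of $\|T-T_L\|_{C^{0,3/4}}$ by $CL^{-1/5}$. Applied to $T_L$ with $\beta=21/10$, it bounds those of $\|\nabla T_L\|_\infty$ by $CL^{1/20}$.

Let $T^0=T_1$ and $T^i=T_{2^i}-T_{2^{i-1}}$, and let $\mathsf C_i(x,y)$ be the covariance of $\nabla T^i$. By (2.1), we have $|\mathsf C_i|\le C$ and $\int|\mathsf C_i(x,y)|^2dy\le C4^{-i}$.

Let $Z^{ij}$ be $\nabla T^i\cdot\nabla T^j$ minus its expectation. By Wick's formula, its covariance is at most $2|\mathsf C_i||\mathsf C_j|$ in absolute value. Consequently $\mathbb E\|Z^{ij}\|^2\le C$, and Schur's test gives $\mathbb E\langle Z^{ij},Y_{km}\rangle^2\le C2^{-i-j}$. Splitting at the degree $2^{(i+j)/2}$ yields

$$\mathbb E\|Z^{ij}\|_{H^{-1/2}}^2\le C2^{-(i+j)/2}.$$

So $Z_L$ converges in $L^2(\Omega;H^{-1/2})$ at the rate $L^{-1/4}$. The Borel–Cantelli lemma along powers of two finishes the proof. ∎

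Define $\mathfrak q$ and $\mathfrak m$ by the same formulas with $a=e^{-2T}$ and $Z$. The standard product estimates (for the Hölder factor, see [13, Proposition A.3]) give

$$\|avw\|_{H^{1/2}}\le C\|a\|_{C^{0,3/4}}\|v\|_{H^1}\|w\|_{H^{3/4}}. \tag{3.1}$$

By interpolation, $\mathfrak q_L+C_\omega\mathfrak m_L$ and $\mathfrak q+C_\omega\mathfrak m$ are equivalent to $\|\cdot\|^2_{H^1}$, uniformly in $L$. In addition,

$$|(\mathfrak q-\mathfrak q_L)(v,w)|\le C_\omega L^{-1/6}\|v\|_{H^1}\|w\|_{H^1},\qquad |(\mathfrak m-\mathfrak m_L)(v,w)|\le C_\omega L^{-1/6}\|v\|\|w\|. \tag{3.2}$$

We define $H$ as the self-adjoint operator with the form $e^{-T}v\mapsto\mathfrak q(v,v)$, $v\in H^1$. It is the norm resolvent limit of the $H_L$, which is the usual meaning of (1.1). Its eigenvalues are denoted by $\lambda_1\le\lambda_2\le\cdots$, and those of $H_K$ by $\lambda_i^K$.

**Proposition 3.2.** *Almost surely, the following holds for all large $\ell$.*

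1. *For all $i$, $|\lambda_i-\lambda_i^K|\le\ell^{-11}(1+|\lambda_i^K|)$.*
2. *If $H\psi=\lambda\psi$, $\|\psi\|=1$, and $|\lambda|\le2\ell^2$, then $u=e^{T-T_K}\psi\in H^1$ satisfies*

$$\tfrac12|\psi|\le|u|\le2|\psi|,\qquad\|(I-\Pi_M)u\|_\infty\le1,\qquad\|B(H_K-\lambda)u\|\le\ell^{-2}.$$

*Proof.* The first claim follows from (3.2) and the min-max principle. The pointwise comparison in the second follows from Lemma 3.1.

Write $\psi=e^{-T}v$. Then $\|v\|_{H^1}\le C_\omega\ell$ and

$$-\nabla\cdot(a\nabla v)=(\lambda-g\xi_0+Z)av.$$

By (3.1), the right hand side has $H^{-3/4}$ norm at most $C_\omega\ell^2$. For a positive coefficient in $C^{0,3/4}$, the solution operator is bounded from $H^{-3/4}$ to $H^{5/4}$ modulo constants [13, Proposition 3.6]. Thus $\|v\|_{H^{5/4}}\le C_\omega\ell^2$.

Bernstein's inequality gives $\|e^{-T_K}\|_{C^2}\le C_\omega K^2$, so $u=e^{-T_K}v$ has $H^{5/4}$ norm at most $C_\omega K^3$. By (2.1),

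$$\|(I-\Pi_M)u\|_\infty\le CM^{-1/4}\|u\|_{H^{5/4}}\le C_\omega K^{-1}.$$

Finally, for $w\in H^1$,

$$\langle(H_K-\lambda)u,w\rangle=\big((\mathfrak q_K-\mathfrak q)-\lambda(\mathfrak m_K-\mathfrak m)\big)(v,e^{T_K}w).$$

By (3.2) and Lemma 3.1, this is at most $C_\omega K^{-1/12}\ell^2\|w\|_{H^1}$. The first bound in (2.2) completes the proof. ∎

## 4. Reduction to one eigenspace

We rescale the truncated operator as

$$\frac{H_K-\ell(\ell+1)-c_K}{g\sqrt N}=D+U_1,\qquad D=\frac{-\Delta-\ell(\ell+1)}{g\sqrt N},\qquad U_1=\frac{\Pi_K\xi}{\sqrt N}.$$

Note that $c_K/\sqrt N\to0$. We first consider deterministic potentials and then return to the random one.

### 4.1. The effective matrix

Call a bounded real potential $U$ *admissible* if $\|U\|_B\le N^{1/10}$. Let $U$ be admissible and $|E|\le N^{1/4}$. On the range of $Q$, the eigenvalues of $BDB$ have modulus at least $\sqrt N/(3g)$. Hence $QB(D+U-E)BQ$ is invertible there, and we may set

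$$R=B\big(QB(D+U-E)BQ\big)^{-1}B,\qquad\Xi=RUP,\qquad\Theta=P-\Xi.$$

The effective matrix on $\mathcal H_\ell$ is the Schur complement

$$F(U,E)=PUP-PURUP.$$

**Lemma 4.1.** *For large $\ell$ the following holds.*

1. *$\|B^{-1}RB^{-1}\|\le CN^{-1/2}$, $\|B^{-1}\Xi\|\le CN^{-1/2}\|U\|_B$, and $\|B^{-1}\Theta\|\le2$. Moreover,*
$$\|F-PUP\|\le CN^{-1/2}\|U\|_B^2,\qquad\|\partial_EF\|\le CN^{-1}\|U\|_B^2.$$
2. *$Q(D+U-E)\Theta=0$ and $\Theta^*(D+U-E)\Theta=F-E$.*
3. *The operator $D+U$ has exactly $N$ eigenvalues $e_1\le\dots\le e_N$ in $(-N^{1/4},N^{1/4})$. They have the indices $\ell^2+1,\dots,\ell^2+N$, and $e_j=\nu_j(F(U,e_j))$.*
4. *If $U+W$ is also admissible, then*
$$F(U+W,E)=F(U,E)+PWP-(PW\Xi+\Xi^*WP)+\mathcal E',$$
*where $\|\mathcal E'\|\le CN^{-1/2}\|W\|_B^2+CN^{-1}\|U\|_B^2\|W\|_B$.*

*Proof.* The first two claims follow from the definitions, from $BP=P$, and from $\partial_EF=-\Xi^*\Xi$.

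By the second claim, the form of $D+U-E$ is block diagonal in the variables $\Theta\phi+y$ with $\phi\in\mathcal H_\ell$ and $y=Qy$. The second block has negative index $\ell^2$, as one sees by deforming $U$ and $E$ to zero. Thus $D+U$ has

$$\ell^2+\#\{j:\nu_j(F(U,E))<E\}$$

eigenvalues below $E$. Each function $\nu_j(F(U,E))-E$ is strictly decreasing in $E$ and changes sign in the given interval. This proves the third claim.

Now add $W$ and take the Schur complement in the same variables. With $R'$ the operator $R$ for $U+W$, we obtain

$$F(U+W,E)=F(U,E)+\Theta^*W\Theta-\Theta^*WR'W\Theta.$$

So $\mathcal E'=\Xi^*W\Xi-\Theta^*WR'W\Theta$, and the first claim bounds both terms. ∎

### 4.2. The local semicircle law

Since $A_k^{\rm G}\le8$, we can realize, on an enlarged probability space, a Gaussian process $(U_s)_{7/8\le s\le1}$ with independent increments that ends at $U_1$ and has the following law. The field $\sqrt NU_s$ is a centered iGRF with spectrum $1-(1-s)A_k^{\rm G}$ for $k\le K$, and its increment over a time $t$ has spectrum $tA_k^{\rm G}$.

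For $W=U_s-U_{s-t}$, Propositions 2.2 and 2.3 give

$$\|U_s\|_B\prec1,\qquad\|W\|_B\prec\sqrt t,\qquad PWP=\sqrt t\,X, \tag{4.1}$$

where $X$ is a GOE matrix independent of $U_{s-t}$.

Fix $E_0\in[-2,2]$. Set $F_s=F(U_s,E_0)$ if $U_s$ is admissible, and $F_s=PU_sP$ otherwise. Lemma 4.1 and (4.1) imply

$$F_s=F_{s-t}+\sqrt t\,X+\mathcal E,\qquad\|\mathcal E\|\prec\sqrt{t/N}. \tag{4.2}$$

Let $\rho_{\rm sc}(E)=\sqrt{4-E^2}/(2\pi)$, and let $m_{\rm sc}$ be its Stieltjes transform.

**Proposition 4.2.** *Fix $\kappa,C_0>0$ and $0<\delta\le1/200$. Then*

$$\langle f,(F_s-z)^{-1}f\rangle-m_{\rm sc}(z)\prec N^{-\delta},$$

*uniformly in $E_0$, in unit vectors $f\in\mathcal H_\ell$, in $s\in[1-C_0N^{-1/30},1]$, and in $z=E+i\eta$ with $|E|\le2-\kappa$ and $N^{-1+20\delta}\le\eta\le10$.*

The proof is given in Appendix B. By a polynomial grid, the bound holds simultaneously for all such $z$. Averaging over a basis gives the same bound for the normalized trace. In particular, for fixed $\varepsilon>0$ and w.o.p.,

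$$\#\{j:|\nu_j(F_s)-E|\le y\}\le CNy\qquad(|E|\le2-\kappa,\ y\ge N^{-1+\varepsilon}). \tag{4.3}$$

## 5. Convergence analysis of the eigenvalue statistics

Universality requires $t\gg1/N$ in (4.2), and then the bound on $\|\mathcal E\|$ exceeds the level spacing $1/N$. We show first that $\mathcal E$ nevertheless moves the eigenvalues by much less than one spacing.

**Proposition 5.1.** *Let $0<\varepsilon\le1/100$, $t=N^{-1+\varepsilon}$, and $\tilde F=F_{1-t}+\sqrt tX$. Then, w.o.p.,*

$$|\nu_j(F_1)-\nu_j(\tilde F)|\le N^{-6/5}$$

*for every $j$ for which one of these eigenvalues lies in $[-2+\kappa,2-\kappa]$.*

*Proof.* Condition on $U_{1-t}$ and write $F^\circ=F_{1-t}$. Fix $|E|\le2-\kappa/2$, and set

$$\tau=tN^\varepsilon,\qquad\Gamma=(|F^\circ-E|+\tau)^{-1/2}.$$

By (4.3), $N^{-1}\operatorname{tr}\Gamma^2\le C\log N$ w.o.p.

Let $Y$ be a centered Gaussian symmetric matrix with $\mathbb E\langle u,Yv\rangle^2\le\varsigma^2/N$ for all unit vectors $u,v$. Expanding in an eigenbasis of $\Gamma$ gives $\|\mathbb E(\Gamma Y\Gamma)^2\|\le\varsigma^2\tau^{-1}N^{-1}\operatorname{tr}\Gamma^2$. Hence, by (A.1),

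$$\|\Gamma Y\Gamma\|\prec\varsigma/\sqrt\tau. \tag{5.1}$$

In particular, $\|\Gamma\sqrt tX\Gamma\|\prec N^{-\varepsilon/2}$.

Next, $\mathcal E=-(PW\Xi+\Xi^*WP)+\mathcal E'$ w.o.p., where $\Xi$ depends only on $U_{1-t}$. For unit $u,v\in\mathcal H_\ell$, the conditional variance of $\langle u,W\Xi v\rangle$ is at most

$$\frac{8t}N\|u\,\Xi v\|^2\le\frac{8t}N\|u\|_4^2\|\Xi v\|_4^2\le\frac{Ct}NN^{1/2}(\log N)\|B^{-1}\Xi\|^2\prec\frac tNN^{-1/2}.$$

Here we used Sogge's inequality, (2.3), and Lemma 4.1. So (5.1) applies to the first part of $\mathcal E$. For the second part, $\|\mathcal E'\|/\tau\prec N^{-1/2}$. Altogether,

$$\|\Gamma\mathcal E\Gamma\|\prec N^{-1/4}.$$

Let $0\le r\le1$, and let $\phi$ be a unit eigenvector of $\tilde F+r\mathcal E$ with eigenvalue within $\tau$ of $E$. Test the eigenvalue equation with $\operatorname{sgn}(F^\circ-E)\phi$. Since the sign commutes with $\Gamma$, we obtain, w.o.p.,

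$$\|\Gamma^{-1}\phi\|^2\le2\tau+\|\Gamma(\sqrt tX+r\mathcal E)\Gamma\|\,\|\Gamma^{-1}\phi\|^2\le2\tau+\tfrac12\|\Gamma^{-1}\phi\|^2.$$

Therefore

$$|\langle\phi,\mathcal E\phi\rangle|\le4\tau\|\Gamma\mathcal E\Gamma\|\prec N^{-5/4+2\varepsilon}.$$

Let $E$ run through a grid of mesh $\tau$. The last bound then controls the derivative in $r$ of every eigenvalue that lies in $[-2+\kappa/2,2-\kappa/2]$. The ordered eigenvalues are continuous and piecewise analytic in $r$, and they move by at most $\|\mathcal E\|=o(1)$. Integration over $r$ proves the claim. ∎

Let $\rho^{(n)}$ be the correlation functions of the $\mathrm{Sine}_1$ process, the bulk limit of the GOE with unit density.

**Theorem 5.2.** *Let $g>0$ and $0<\kappa<1$.*

1. *Almost surely, for every $n$ and every $O\in C_c(\mathbb R^n)$,*
$$\int_0^1\sum_{i_1,\dots,i_n\ \mathrm{distinct}}O\Big(\big(\varrho(\lambda)(\lambda_{i_q}-\lambda-y)\big)_{q=1}^n\Big)\,dy\longrightarrow\int_{\mathbb R^n}O\,\rho^{(n)}$$
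*as $\ell\to\infty$, uniformly in $\lambda\in I_\ell(\kappa)$.*
2. *For any deterministic sequence $\lambda=\lambda(\ell)\in I_\ell(\kappa)$, the point process $\sum_i\delta_{\varrho(\lambda)(\lambda_i-\lambda)}$ converges in distribution to $\mathrm{Sine}_1$.*

*Proof.* By positivity and approximation, it suffices to prove the first claim for one smooth $O$ at a time. Let $\varepsilon=1/(100n)$, and let $t$ and $\tilde F$ be as in Proposition 5.1. Take $\lambda$ from a grid of mesh $\ell^{-2}$ in $I_\ell(\kappa)$, and set

$$E_0=\frac{\lambda-\ell(\ell+1)-c_K}{g\sqrt N},\qquad b=\frac1{g\sqrt N},\qquad\rho=\frac{g\varrho(\lambda)}{\sqrt N}=\rho_{\rm sc}(E_0)+o(1).$$

For large $\ell$ we have $|E_0|\le2-\kappa/2$, so the preceding results apply with a smaller $\kappa$. For a matrix $A$, write

$$S(A;E,\rho)=\sum_{i_1,\dots,i_n\ \mathrm{distinct}}O\big((N\rho(\nu_{i_q}(A)-E))_{q=1}^n\big),\qquad\bar S=\frac1b\int_{E_0}^{E_0+b}S(\tilde F;E,\rho)\,dE.$$

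*Step 1: reduction to $\bar S$.* Rescale the eigenvalues of $H$ in the same way as those of $H_K$. We combine Proposition 3.2, claims 1 and 3 of Lemma 4.1, and Proposition 5.1. They show that, within distance $N^{-2/5}$ of $E_0$, the rescaled eigenvalues of $H$ and the eigenvalues of $\tilde F$ agree up to $CN^{-6/5}$. By the Borel–Cantelli lemma, this holds almost surely for all large $\ell$ and all grid points.

By (4.3), an interval of length $1/N$ near $E_0$ contains at most $CN^\varepsilon$ of these eigenvalues. Hence the integral in the theorem differs from $\bar S$ by $O(N^{-1/5+n\varepsilon})$. The same count allows us to pass from the grid to all $\lambda\in I_\ell(\kappa)$.

*Step 2: the conditional mean.* Let $\mathbb E^\circ$ be the expectation given $U_{1-t}$. Apply Proposition 4.2 with $\delta=\varepsilon/40$. It shows that, w.o.p., $F_{1-t}$ satisfies the hypotheses of Theorem A.1 at every $E\in[E_0,E_0+b]$.

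Let $m^\circ$ be the normalized trace of the resolvent of $F_{1-t}$. For $z=E+iy$ with $0<y\le t$, the map $m\mapsto m^\circ(z+tm)$ sends the closed disc of radius $N^{-\delta/2}$ about $m_{\rm sc}(E)$ into itself. Its unique fixed point in the upper half-plane therefore lies in this disc. Thus the density in Theorem A.1 satisfies $\rho_t(E)=\rho+o(1)$.

Replacing $\rho_t(E)$ by $\rho$ changes $S$ by at most $o(1)$ times the same statistic for a fixed nonnegative test function. The latter has bounded expectation, again by Theorem A.1. Consequently, w.o.p. and uniformly in $E$,

$$\mathbb E^\circ S(\tilde F;E,\rho)=\int O\rho^{(n)}+o(1), \tag{5.2}$$

with a deterministic $o(1)$. The same then holds for $\mathbb E^\circ\bar S$.

*Step 3: concentration.* Regard $\bar S$ as a function of the eigenvalues of $\tilde F$. W.o.p., at most $CNb$ of its partial derivatives are nonzero, and each is at most $CN^{(n-1)\varepsilon}/b$. By the Hoffman–Wielandt inequality, its gradient in the standard Gaussian coordinates of $X$ satisfies

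$$|\nabla\bar S|^2\le C\,\frac tN\,Nb\,\frac{N^{2(n-1)\varepsilon}}{b^2}\le CN^{-2/5}\quad\text{w.o.p.}$$

The gradient is always polynomially bounded. Hence (A.2) gives $\bar S-\mathbb E^\circ\bar S\prec N^{-1/5}$. A union bound over the grid and the Borel–Cantelli lemma prove the first claim.

For the second claim, fix $\varepsilon=1/100$. On an event of overwhelming probability that does not depend on $O$, (5.2) holds at $E=E_0$ for all $n$. The $\mathrm{Sine}_1$ process is determined by its correlation functions, so the rescaled eigenvalue process of $\tilde F$ converges to it in distribution. By Step 1, the process of $H$ differs from it locally by shifts that tend to zero in probability. ∎

**Remark 5.3.** The case $n=1$ shows that $[\lambda,\lambda+1]$ contains $(1+o(1))\varrho(\lambda)$ eigenvalues. The $\ell$-th cluster has $N$ eigenvalues in total, by Lemma 4.1 and Proposition 3.2. Thus its rescaled empirical distribution converges almost surely to the semicircle law, and $I_\ell(\kappa)$ contains asymptotically a proportion $1-O(\kappa^{3/2})$ of it.

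## 6. Uniform bounds for eigenfunctions

The reduction of Section 4 also applies to the approximate eigenfunctions from Proposition 3.2.

**Theorem 6.1.** *Let $g,\varepsilon>0$ and $0<\kappa<1$. Almost surely, every normalized eigenfunction $\psi$ of $H$ with eigenvalue in $I_\ell(\kappa)$, $\ell\ge1$, satisfies*

$$\|\psi\|_\infty\le C_\omega\ell^\varepsilon.$$

*Proof.* Every eigenfunction is bounded, since $e^T\psi\in H^{5/4}$. So we may assume that $\ell$ is large and that $\varepsilon\le1/10$.

Let $\eta=N^{-1+\varepsilon}$, and let $G(z)=(F_1-z)^{-1}$ with $E_0=0$. The vectors $k_x=N^{-1/2}P(x,\cdot)$ have norm one by (2.1). Propositions 2.2 and 4.2, a polynomial grid in $x$ and $E$, and the Borel–Cantelli lemma show that, almost surely for large $\ell$,

$$\|U_1\|_B\le N^{\varepsilon/4},\qquad\|G(E+i\eta)k_x\|^2=\frac{\operatorname{Im}\langle k_x,G(E+i\eta)k_x\rangle}\eta\le\frac C\eta$$

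for all $x$ and all $|E|\le2-\kappa/2$.

Let $u$ be as in Proposition 3.2, and let $E$ be the rescaled eigenvalue of $\psi$. Then $r=(D+U_1-E)u$ satisfies $\|Br\|\le\ell^{-2}$. Put $\phi=Pu$, so that $\|\phi\|\le2$. The second claim of Lemma 4.1 gives

$$(F(U_1,E)-E)\phi=\Theta^*r,\qquad Qu=-\Xi\phi+Rr.$$

By the first identity and the bound on $\partial_EF$, we have $\|(F_1-E-i\eta)\phi\|\le3\eta$. Hence

$$|\phi(x)|=\sqrt N\,|\langle k_x,\phi\rangle|\le3\eta\sqrt N\,\|G(E+i\eta)k_x\|\le CN^{\varepsilon/2}.$$

By the second identity, $\|B^{-1}Qu\|\le CN^{-1/2+\varepsilon/4}$. Using (2.1) and (2.2), we obtain

$$\|\Pi_MQu\|_\infty\le C(N\log N)^{1/2}\|B^{-1}Qu\|\le CN^{\varepsilon/2}.$$

Since $\|(I-\Pi_M)u\|_\infty\le1$ and $|\psi|\le2|u|$, the theorem follows. ∎

**Remark 6.2.** The edges of the clusters are not covered by Theorems 5.2 and 6.1. The proofs use the multiplicities of the round sphere through Proposition 2.3. They make no claim about the Anderson model on a lattice or about deterministic chaotic systems.

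## Appendix A. Results from probability and random matrix theory

We use two Gaussian inequalities. If $Y$ is a centered Gaussian symmetric $d\times d$ matrix, then by [23, Theorem 4.1]

$$\mathbb P(\|Y\|\ge u)\le2d\exp\Big(-\frac{u^2}{2\|\mathbb EY^2\|}\Big). \tag{A.1}$$

If $\Phi$ is a Lipschitz function of a standard Gaussian vector and $p\ge2$, then by the Maurey–Pisier inequality [21]

$$\|\Phi-\mathbb E\Phi\|_{L^p}\le C\sqrt p\,\big\||\nabla\Phi|\big\|_{L^p}. \tag{A.2}$$

The following is a special case of fixed energy universality for Dyson Brownian motion. The statistic $S$ is the one defined in Section 5.

**Theorem A.1** (Landon, Sosoe, and Yau [15, Theorem 2.2]). *Fix $0<\varepsilon<1/4$, $C_1>1$, and $O\in C_c^\infty(\mathbb R^n)$, and let $t=N^{-1+\varepsilon}$. Let $A$ be a deterministic real symmetric $N\times N$ matrix with $\|A\|\le N$, and let $|E|\le2$. Assume that $m_A(z)=N^{-1}\operatorname{tr}(A-z)^{-1}$ satisfies*

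$$C_1^{-1}\le\operatorname{Im}m_A(E'+i\eta)\le C_1\qquad\text{for }|E'-E|\le N^{-1/4},\quad N^{-1+\varepsilon/2}\le\eta\le10.$$

*Let $m_t(z)$ be the unique solution of $m=m_A(z+tm)$ in the upper half-plane, and set $\rho_t(E)=\pi^{-1}\operatorname{Im}m_t(E+i0)$. Then, for a GOE matrix $X$ and uniformly in such $A$ and $E$,*

$$\mathbb E\,S(A+\sqrt tX;E,\rho_t(E))\longrightarrow\int O\rho^{(n)}.$$

## Appendix B. Proof of the local semicircle law

We prove Proposition 4.2 by induction on the scale $\eta$. Each step uses a new Gaussian component, in the spirit of the method of characteristics [20].

Write $G_{ff}=\langle f,Gf\rangle$, and let $m_G$ be the normalized trace of $G$. For a GOE matrix $X$ and a deterministic complex symmetric $G$,

$$\mathbb E\,XGX=m_G+G/N. \tag{B.1}$$

**Base case: $\eta\ge N^{-1/20}$.** By Lemma 4.1, we may replace $F_s$ by $PU_sP$. This changes the resolvent by $O_\prec(N^{-1/2}\eta^{-2})$.

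Let $G=(PU_sP-z)^{-1}$. Isotropy and Schur's lemma give $\mathbb EG=\bar mP$ for a scalar $\bar m$. By Sogge's inequality, the gradient of $G_{ff}$ in the Gaussian coordinates is at most

$$N^{-1/2}\|Gf\|_4^2\le CN^{-1/4}\eta^{-2}.$$

So (A.2) bounds every $L^p$ norm of $G_{ff}-\bar m$ by $C_pN^{-3/20}$.

The covariance of $PU_sP$ is that of $PU_1P$ minus $1-s$ times that of the GOE. Gaussian integration by parts and (B.1) therefore yield, with $k_x=N^{-1/2}P(x,\cdot)$,

$$1+z\bar m=-\mathbb E\int G_{k_xk_x}^2\,dx+(1-s)\,\mathbb E\big[m_G^2+N^{-2}\operatorname{tr}G^2\big]=-s\bar m^2+O(N^{-3/10}).$$

Thus $\bar m$ is bounded, and $1+z\bar m+\bar m^2=O(N^{-1/30})$. The roots of this polynomial are $m_{\rm sc}$ and $1/m_{\rm sc}$. Since $\operatorname{Im}(1/m_{\rm sc})\le-c$ and $\operatorname{Im}\bar m>0$, it follows that $\bar m=m_{\rm sc}+O(N^{-1/30})$.

**Induction step.** Suppose that the claim holds for $\eta\ge\eta_0$ and for all $\kappa$ and $C_0$, where $N^{-1+20\delta}\le\eta_0\le N^{-1/20}$. We prove it for $\eta_0N^{-\delta}\le\eta\le\eta_0$. A bounded number of such steps completes the proof.

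Let $t=\eta_0N^{2\delta}\le N^{-1/30}$, and set

$$G=(F_s-z)^{-1},\qquad \tilde G=(F_{s-t}+\sqrt tX-z)^{-1},\qquad G^\circ(w)=(F_{s-t}-w)^{-1}.$$

For the Stieltjes transform $h$ of a probability measure, $\eta\operatorname{Im}h$ increases and $\eta^{-1}\operatorname{Im}h$ decreases in $\eta$. Also $|h'|\le\eta^{-1}\operatorname{Im}h$. The hypothesis at $E+i\eta_0$ therefore gives, w.o.p.,

$$cN^{-\delta}\le\operatorname{Im}G_{ff}\le|G_{ff}|\le CN^\delta. \tag{B.2}$$

By (4.2), $\|\mathcal E\|/\eta\prec N^{-8\delta}$. The resolvent identity and $\|Gf\|^2=\eta^{-1}\operatorname{Im}G_{ff}$ then show that

$$|\tilde G_{ff}-G_{ff}|\prec N^{-8\delta}\operatorname{Im}G_{ff}\prec N^{-7\delta}.$$

In particular, (B.2) holds for $\tilde G_{ff}$ and $m_{\tilde G}$, and $\|\tilde Gf\|^2\le CN^{2\delta}/\eta_0$ w.o.p.

Let $\mathbb E^\circ$ be the expectation over $X$. The gradient of $\tilde G_{ff}$ in the coordinates of $X$ is at most $\sqrt{2t/N}\,\|\tilde Gf\|^2\prec N^{-7\delta}$. By (A.2),

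$$|\tilde G_{ff}-\mathbb E^\circ\tilde G_{ff}|+|m_{\tilde G}-\bar m|\prec N^{-7\delta},\qquad\text{where now }\bar m=\mathbb E^\circ m_{\tilde G}.$$

Set $w=z+t\bar m$. By (B.2), w.o.p.,

$$\operatorname{Im}w\ge ctN^{-\delta}\ge\eta_0,\qquad|w-z|\le CtN^\delta\le N^{-\delta}.$$

The induction hypothesis for $F_{s-t}$ holds simultaneously at all spectral parameters, so it applies at the random point $w$. It gives

$$G^\circ(w)_{ff}=m_{\rm sc}(z)+O_\prec(N^{-\delta}),\qquad\|G^\circ(w)f\|^2\le C/\eta_0\quad\text{w.o.p.}$$

Finally, integration by parts in $X$ and (B.1) yield

$$\mathbb E^\circ\tilde G-G^\circ(w)=t\,G^\circ(w)\,\mathbb E^\circ\big[(m_{\tilde G}-\bar m)\tilde G+N^{-1}\tilde G^2\big].$$

The $ff$ entry of the right hand side is

$$\prec t\,\eta_0^{-1/2}\cdot N^\delta\eta_0^{-1/2}\big(N^{-7\delta}+(N\eta)^{-1}\big)\prec N^{-4\delta}.$$

Combining these estimates gives $G_{ff}-m_{\rm sc}(z)\prec N^{-\delta}$. ∎
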